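# Magnetization-induced coexistence of a condensate and a Mott insulator in the two-component Bose-Hubbard model: a proof beyond mean field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean-field theory predicts that a population imbalance can make one component of a lattice Bose mixture superfluid while the other remains a Mott insulator. We prove that this hybrid phase exists in the full two-component Bose-Hubbard model. The proof covers every dimension $d\ge2$ and every interspecies coupling $|U_{ab}|<U$, has no occupation cutoff, and is uniform in the volume. The minority component has exactly integer filling, a charge gap and exponentially decaying correlations, with bounds independent of the majority filling. The majority component is Bose condensed, with a condensate fraction that tends to one as the magnetization grows. For fillings $n_a\gg n_b$, the phase occupies the window $U/n_a\lesssim J\lesssim(U-|U_{ab}|)/n_b$. At fixed magnetization it forms an incompressible lobe that contains a condensate.

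## I. Introduction

The Bose-Hubbard model describes the competition between tunnelling, which favours a superfluid (SF), and on-site repulsion, which favours a Mott insulator (MI). In a mixture, this competition can have a different outcome for each component. Hybrid SF+MI phases have been found by mean-field methods and quantum Monte Carlo simulations [1–4]. The effect of a superfluid background on a Mott lobe has also been treated by a polaron ansatz [5].

Stachowiak, Dunikowski and Witkowska [6] found, in mean-field theory, that magnetization produces such a phase even when the two components have equal tunnelling and equal intraspecies repulsion. They derived a separate MI boundary for each component. As they point out, the minority boundary is unreliable, because their expansion starts from a state in which the majority component is still insulating.

Rigorous results address the two halves of the problem separately, in other models. Single-component Mott phases are controlled by perturbing a gapped product state [7,8]. Hard-core bosons at half filling in a staggered potential are known to have both a condensed and a Mott phase [9]. For the single-component model, mean-field theory gives the exact energy at infinite coordination number [10]. Recently, Grover proved a charge gap for the strongly repulsive Fermi-Hubbard model without assuming a gap in the spin sector [11], and condensation was proved for the dilute hard-sphere gas [12]. To our knowledge, the hybrid phase of an interacting mixture has not been established.

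Here we prove its existence for the Hamiltonian of Ref. [6]. In the regime we consider, the majority component is gapless and its tunnelling energy per site greatly exceeds $U$, so the atomic limit is not a useful starting point. Our main tool is a local energy inequality. We obtain it by removing a minority defect together with a random number of majority atoms that screen it. This changes the majority tunnelling energy by an amount of order $J$, however large the filling is.

The gap then follows from a space-time Peierls argument related to those of Refs. [9,11]. For condensation we use a second-moment estimate over random routes that rarely meet. Such routes originate in Refs. [13,14]. They were applied to synchronization and classical spins in Refs. [15,16], and to Bose condensation in Ref. [12], which also uses an exact cancellation away from route encounters. Our routes run forward in imaginary time and only add an atom, so they need no detours around depleted regions.

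## II. The model

On the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $L\ge3$ and $V=L^d$, consider

$$
H=-J\sum_{\langle x,y\rangle}(a_x^\dagger a_y+b_x^\dagger b_y)+\sum_x\Big[\frac U2p_x(p_x-1)+\frac U2q_x(q_x-1)+U_{ab}p_xq_x-\mu_ap_x-\mu_bq_x\Big].\tag{1}
$$

Here $p_x=a_x^\dagger a_x$, $q_x=b_x^\dagger b_x$, and the first sum runs over ordered nearest-neighbour pairs. We assume $J>0$ and $|U_{ab}|<U$. The atom numbers $N_a,N_b$ and the magnetization $M=N_a-N_b$ are conserved.

Fix an integer $n\ge0$, which will be the filling of the component $b$. Put $\lambda=U_{ab}/U$ and $D=U-|U_{ab}|$, and replace the chemical potentials by

$$
\rho=\frac{\mu_a-U_{ab}n}{U}+\frac12,\qquad \nu=\mu_b-U\Big(n-\frac12\Big)-U_{ab}\rho .\tag{2}
$$

Throughout, we assume $\rho\ge0$ and write

$$
R=\rho+1,\qquad \delta=\frac D2-|\nu| .
$$

With $k=q-n$ and $X=p-\rho+\lambda k$, the on-site energy is, up to a constant that we drop,

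$$
w(p,q)=\frac U2X^2+\frac U2(1-\lambda^2)k^2-\nu k.\tag{3}
$$

In the basis of occupation configurations $\sigma=(p_x,q_x)_{x\in\Lambda}$ we have $H=W-T$, where $W=\sum_xw(p_x,q_x)$. The matrix $T$ connects $\sigma$ to $\sigma+e$, where the hop $e$ moves one atom from $x$ to a neighbour $y$. Its amplitude is

$$
t_e(\sigma)=J\sqrt{p_x(p_y+1)}\quad\text{or}\quad J\sqrt{q_x(q_y+1)},
$$

according to the component.

Each sector $(N_a,N_b)$ is finite-dimensional. By the Perron-Frobenius theorem, its lowest state is unique, positive and translation invariant. Since $W$ grows quadratically with the occupations and $T$ only linearly, some sector attains the overall minimum $E_0$. A *ground state* $\psi$ means the normalized lowest state of any such sector. We write $K=H-E_0\ge0$.

The letter $C$ denotes positive constants that depend only on $d$ and may change between lines. One further constant $C_0=C_0(d)$ is chosen sufficiently large after all of them. We write $|x-y|$ for the graph distance, and $S^+$ for a set $S\subset\Lambda$ together with its neighbours.

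## III. Analytical results: bounds beyond mean field

The first result holds for every filling of the component $a$.

**Theorem 1.** *Let $d\ge1$ and $\Delta:=\delta-C_0J(n+1)\ge0$. Then*

$$
H-E_0\ge\Delta\,|N_b-nV|.\tag{4}
$$

*Every ground state satisfies $N_b=nV$, $|N_a/V-\rho|\le C$, and*

$$
\langle b_x^\dagger b_y\rangle\le C(n+1)\,2^{-|x-y|}.\tag{5}
$$

*The counterflow and pair correlations $\langle O_x^\dagger O_y\rangle$, with $O=a^\dagger b$ or $O=ab$, obey (5) with an extra factor $R$.*

The second result uses the conditions

$$
\delta\ge C_0J,\qquad \delta R\ge J(n+1),\tag{6}
$$

which follow from the hypothesis of Theorem 1.

**Theorem 2.** *Let $d\ge2$, assume (6), and let $JR\ge C_0U$. Then, in every ground state and for all $x,y$,*

$$
\langle a_x^\dagger a_y\rangle\ge\Big(1-C\sqrt{\frac U{JR}}\Big)\frac{N_a}V\ge\frac{N_a}{2V}.\tag{7}
$$

*Moreover, the lowest energy in the sector $(N_a+1,N_b)$ is at most $E_0+CU/L$.*

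Summing (7) over $x,y$ shows that the bracket is a lower bound on the condensate fraction. The hybrid phase therefore exists throughout the region

$$
\boxed{\ \frac{C_0U}{\rho+1}\le J<\frac{D/2-|\nu|}{C_0(n+1)}\ }\tag{8}
$$

For any $n$, any $|U_{ab}|<U$ and any $|\nu|<D/2$, this interval is nonempty at large enough magnetization per site, $M/V=\rho-n+O(1)$.

### A. Local energy bounds

Operator inequalities are understood on finitely supported vectors. We repeatedly use the fact that a symmetric matrix with nonnegative entries is bounded above by the diagonal matrix of its row sums. This follows from $2|f(\sigma)f(\sigma')|\le|f(\sigma)|^2+|f(\sigma')|^2$.

Let $\Phi$ be a random map on configurations, such that $\Phi\sigma$ takes finitely many values for each $\sigma$. Define the loss of an allowed hop by

$$
\ell_e(\sigma)=\begin{cases}[t_e(\sigma)-t_e(\Phi\sigma)]_+&\text{if }\Phi(\sigma+e)=\Phi\sigma+e,\\ t_e(\sigma)&\text{otherwise.}\end{cases}
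$$

**Lemma 1.** *With the right side read as a diagonal operator,*

$$
K\ge\mathbb E\Big[W-W\circ\Phi-\sum_e\ell_e\Big].
$$

*Proof.* Since $T$ has nonnegative entries, it suffices to test vectors $f\ge0$. Define $f'\ge0$ by

$$
f'(\sigma')^2=\mathbb E\sum_{\sigma:\,\Phi\sigma=\sigma'}f(\sigma)^2 .
$$

Then $\|f'\|=\|f\|$ and $\langle f',Wf'\rangle=\langle f,\mathbb E[W\circ\Phi]f\rangle$. The Cauchy-Schwarz inequality gives

$$
f'(\sigma')f'(\sigma'+e)\ge\mathbb E\sum_{\sigma:\,\Phi\sigma=\sigma',\ \Phi(\sigma+e)=\sigma'+e}f(\sigma)f(\sigma+e).
$$

Hence

$$
\langle f',Tf'\rangle\ge\langle f,Tf\rangle-\sum_{\sigma,e}\mathbb E[\ell_e(\sigma)]f(\sigma)f(\sigma+e).
$$

Because $\ell_e(\sigma)=\ell_{-e}(\sigma+e)$, the row-sum bound applies to the last term. The claim now follows from $\langle f',Kf'\rangle\ge0$. ∎

Three observations prepare the applications of Lemma 1. Put

$$
F_x=X_x^2+k_x^2,\qquad Y_x=1+F_x/R .
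$$

*Screening.* Given $k$, let $j$ be a binomial variable with $|k|$ trials and success probability $|\lambda|$, multiplied by the sign of $\lambda k$. Then

$$
|j|\le|k|,\qquad \mathbb Ej=\lambda k,\qquad \operatorname{Var}j=|k||\lambda|(1-|\lambda|).
$$

It follows that $\mathbb E\,w(p+j,n)=\frac U2(X^2+\operatorname{Var}j)$. Since $\rho\ge0$, replacing $p+j$ by its positive part cannot increase this energy. Using $|k|\le k^2$, we obtain

$$
w(p,q)-\mathbb E\,w\big((p+j)_+,n\big)\ge\frac U2\big[1-\lambda^2-|\lambda|(1-|\lambda|)\big]k^2-|\nu|k^2=\delta k^2.\tag{9}
$$

The variable $X$, which fluctuates strongly in a condensate, has cancelled.

*Cost of a shift.* For an allowed $a$-hop from $x$ to $y$, put $A=p_x\ge1$ and $A'=p_y+1$. We claim that

$$
\frac RA+\frac R{A'}+\frac{A'}A+\frac A{A'}\le C(Y_x+Y_y).\tag{10}
$$

Indeed, $(A-R)^2\le3RY_x$ and $(A'-R)^2\le3RY_y$. If $A\ge R/2$, then $R/A\le2$ and $A'/A\le CY_y$. If $A<R/2$, then $R\le12Y_x$, and both $R/A$ and $A'/A$ are at most $R+\sqrt{3RY_y}\le C(Y_x+Y_y)$. The other two terms are symmetric.

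Now suppose $\Phi$ replaces each $p_x$ by $(p_x+j_x)_+$, with integers $j_x$ that do not depend on the $a$ occupations. If $A+j_x\ge1$ and $A'+j_y\ge1$, the hop survives with amplitude $J\sqrt{(A+j_x)(A'+j_y)}$. Otherwise $|j_x|\ge A$ or $|j_y|\ge A'$. Since $\sqrt s\ge s$ on $[0,1]$, both cases give

$$
\ell_e\le J\sqrt{AA'}\Big(\frac{|j_x|}A+\frac{|j_y|}{A'}\Big)\le CJ\,(j_x^2+j_y^2+Y_x+Y_y).\tag{11}
$$

*Removal of boundary terms.* Let $\chi_x\ge0$ and $\alpha\ge0$. Suppose an operator $Z$ satisfies

$$
Z\ge\sum_S\chi_x-\frac14\sum_{S^+}\chi_x-\alpha|S|\quad\text{for every }S .
$$

Apply this to the $r$-neighbourhoods $S_r$ of $S$, for $r\ge0$, and average with weights $2^{-r-1}$. The second sums cancel at most half of the first, and $|S_r|\le(2r+1)^d|S|$. Therefore

$$
Z\ge\frac12\sum_S\chi_x-C\alpha|S|.\tag{12}
$$

**Lemma 2.** *Assume (6). For every $S\subset\Lambda$, and every $B\subset\Lambda$ with $|B|\le2$,*

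$$
\sum_{x\in S}Y_x\le C\Big(|S|+\frac K{\delta R}\Big),\tag{13}
$$

$$
\frac\delta4\sum_{x\in S}k_x^2\le K+CJ(n+1)|S|,\tag{14}
$$

$$
2U\sum_{x\in B}X_x\le K+CU\Big(1+\frac K{\delta R}\Big).\tag{15}
$$

*Proof of (13).* Let $p_0$ be an integer nearest to $\rho$, and let $w_0=w(p_0,n)\le U/8$. Equations (9) and (3) give, respectively,

$$
w-w_0\ge\delta k^2,\qquad w-w_0\ge\frac U2\Big(X^2-\frac14\Big)+\delta k^2 .
$$

Their convex combination, with weight $2\delta/U\le1$ on the second, is $w-w_0\ge\delta(F-\frac14)$.

Let $\Phi$ reset every site of $S$ to $(p_0,n)$. Only hops touching $S$ suffer a loss. Since $p_x\le R+F_x$ and $q_x\le n+F_x$, their total amplitude is at most $CJ\sum_{S^+}(R+n+F_x)$. Lemma 1 and (6) yield

$$
K\ge\delta\sum_SF_x-CJ\sum_{S^+}F_x-C\delta R|S|.
$$

For large $C_0$ we have $CJ\le\delta/4$, and (12) gives (13).

*Proof of (14).* Let $\Phi$ replace $(p_x,q_x)$ by $((p_x+j_x)_+,n)$ on $S$. Here a screening variable is drawn for each site and each possible value of $k_x$, and $j_x$ is the one belonging to the actual value.

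By (9), the mean gain in $W$ is at least $\delta\sum_Sk_x^2$. By (11), the $a$-hops lose at most $CJ\sum_{S^+}(k_x^2+Y_x)$. The $b$-hops touching $S$ lose at most their total amplitude, which is bounded by $CJ\sum_{S^+}(n+1+k_x^2)$. Other hops lose nothing.

Equations (13) and (6) give $CJ\sum_{S^+}Y_x\le K+CJ|S|$. Thus

$$
2K\ge\delta\sum_Sk_x^2-CJ\sum_{S^+}k_x^2-CJ(n+1)|S|,
$$

and (12) gives (14).

*Proof of (15).* Let $\Phi$ replace $p_x$ by $(p_x-2)_+$ on $B$. If $p_x\ge2$, the gain at $x$ is $2UX_x-2U$. If $p_x\le1$, the gain is $U(p_xX_x-p_x^2/2)$, and $X_x\le2-R+|k_x|\le2Y_x$. In both cases the gain is at least $2UX_x-CUY_x$.

Only $a$-hops touching $B$ suffer a loss, and by (11) it totals at most $CJ\sum_{B^+}Y_x$. Since $J\le U$, Lemma 1 and (13) give (15). ∎

The error term in (14) does not contain $R$. This is what allows the insulator to survive next to a dense condensate.

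### B. Mott insulator in the component $b$

A history $\omega$ on $[0,\beta]$ is a piecewise constant configuration with finitely many hops. The Dyson expansion reads

$$
\langle f,e^{-\beta K}g\rangle=\int d\omega\,f(\omega_\beta)\,\mathcal A(\omega)\,g(\omega_0),\qquad
\mathcal A(\omega)=e^{-\int_0^\beta(W(\omega_s)-E_0)ds}\prod_{\text{hops}}t_e .\tag{16}
$$

Here $\int d\omega$ sums over initial configurations and hop sequences, and integrates over the ordered hop times. For $f=g=\psi$ the integrand is a probability density. We now prove Theorem 1.

*Defects are rare.* Put $\theta=(8d+8)^2$ and $\tau=8\ln\theta/\delta$. Let $T_S$ be the part of $T$ consisting of $b$-hops that touch $S$, and define

$$
K_S=K-(\theta-1)T_S-\frac\delta{16}\sum_{x\in S}k_x^2 .
$$

The row-sum bound gives $T_S\le CJ\sum_{S^+}(n+1+k_x^2)$. By (14), for large $C_0$, each subtracted term is at most $K/4+CJ(n+1)|S|$. Hence

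$$
K_S+\alpha|S|\ge K/2,\qquad \alpha=CJ(n+1),\qquad e^{\alpha\tau}\le2.\tag{17}
$$

Divide time into slots of length $\tau$. A cell $(x,i)$ is the site $x$ during slot $i$. Call it *bad* if a $b$-hop touches it, or if $k_x\ne0$ throughout it.

Let $\mathcal S$ be a set of cells, with sites $S_i$ in slot $i$. Replacing $K$ by $K_{S_i}$ in each slot can only increase the weight of a history. If all cells of $\mathcal S$ are bad, it multiplies the weight by at least $\theta^{|\mathcal S|/2}$. This is because a hop contributes $\theta$ and touches two cells, while a cell with $k_x\neq0$ throughout contributes at least $e^{\delta\tau/16}=\theta^{1/2}$. Consequently

$$
\mathbb P(\text{all cells of }\mathcal S\text{ are bad})\le\theta^{-|\mathcal S|/2}\prod_i\|e^{-\tau K_{S_i}}\|\le(4d+4)^{-|\mathcal S|}.\tag{18}
$$

*Integer filling.* Each cell has at most $2d+2$ neighbours in space-time. For a connected cluster of bad cells, define its charge in a slot as the sum of $k_x$ over its cells in that slot.

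This charge is constant within a slot, because both ends of a $b$-hop lie in the same cluster. It is also unchanged between slots, because a site with $k_x\ne0$ at a slot boundary makes both adjoining cells bad.

If $N_b\ne nV$, every history therefore has a cluster of nonzero charge, and this cluster meets every slot. With $m$ slots, it contains a self-avoiding chain of $m$ bad cells starting in the first slot. Equation (18) then gives

$$
1\le V(2d+2)^m(4d+4)^{-m}=V2^{-m},
$$

which is false for large $m$. Thus $N_b=nV$.

*Gap.* Change $\mu_b$ by $\pm\Delta$ at fixed $\mu_a$. This leaves $\rho$ unchanged and preserves the hypothesis of Theorem 1. The ground states of $H\mp\Delta(N_b-nV)$ therefore have $N_b=nV$, so their energy is $E_0$. This proves (4).

*Density of $a$.* Equation (15) gives $\langle X_x\rangle\le C$. The map $p_x\mapsto p_x+1$ has no loss, so Lemma 1 gives $\langle X_x\rangle\ge-1/2$. Since $\langle k_x\rangle=0$, we obtain $|N_a/V-\rho|\le C$.

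*Correlations.* Let $O$ be $b$, $a^\dagger b$ or $ab$. Put $\kappa=n+1$ in the first case and $\kappa=R(n+1)$ in the others. We have

$$
q\le n+k^2,\qquad (p+1)q\le C(n+1)(R+Rk^2+F).
$$

Thus (13) and (14) give $O_x^\dagger O_x\le C\kappa(1+K/\delta)$, which settles the case $x=y$. With (17) and $\tau\delta\ge1$, it also gives

$$
\|O_xe^{-\tau K_S}\|\le C\sqrt\kappa\;2^{|S|}.\tag{19}
$$

For $r=|x-y|\ge1$, expand

$$
\langle O_x^\dagger O_y\rangle=\langle\psi,e^{-r\tau K}O_x^\dagger O_y\,e^{-r\tau K}\psi\rangle
$$

in histories, with the insertion at time zero. All weights are nonnegative. Declare the four cells at $x$ and $y$ adjoining time zero to be bad.

If the cluster containing the two cells at $x$ does not contain those at $y$, its charge jumps by one at time zero. It then extends through all $r$ slots on at least one side. In either case, it contains a self-avoiding chain of $r$ cells starting at $(x,0)$.

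There are at most $(2d+2)^r$ such chains. For each, discard the declared cells and repeat the estimate (18), using (19) in the two central slots. The resulting weight is at most $C\kappa(4d+4)^{-(r-4)}$. Summing over chains gives $C\kappa2^{-r}$ and completes the proof of Theorem 1. ∎

### C. Condensate in the component $a$

To prove Theorem 2, we now set

$$
\eta=\sqrt{\frac U{JR}},\qquad\tau=\frac\eta U,\qquad\beta=dL\tau .
$$

Let $1_x$ denote one $a$ atom at $x$, and let $\Gamma_x$ be the isometry $|\sigma\rangle\mapsto|\sigma+1_x\rangle$. We shall show that, for all $x,y$,

$$
G:=\langle\Gamma_y\psi,e^{-\beta K}\Gamma_x\psi\rangle\ge1-C\eta.\tag{20}
$$

*Random routes.* Choose a representative $\mathbf v\in\mathbb Z^d$ of $y-x$ with $|\mathbf v|_\infty\le L/2$. For integers $r\ge0$ and $i$, define the tent function $g_{r,i}(t)=(1-|2^{-r}t-i|)_+$. Keep only the tents supported in $[0,L]$. With independent $\xi_{r,i}$ uniform on $[0,1]^d$, put

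$$
z_t=x+\Big\lfloor\frac{t\mathbf v}L+\frac1{16}\sum_{r,i}2^{3r/4}g_{r,i}(t)\,\xi_{r,i}\Big\rfloor\pmod L,\qquad t=0,\dots,L.
$$

Then $z_0=x$ and $z_L=y$. Each coordinate inside the floor has slope at most $\frac12+\frac1{16}\sum_r2^{-r/4}<1$ in absolute value. So each coordinate of $z_t$ changes by at most one per step.

For two independent routes $z,z'$, call $t\in\{0,\dots,L-1\}$ an *encounter* if $|z_t-z'_t|_\infty\le2$ on the torus. Let $\mathcal N$ be the number of encounters.

Take $0\le s\le t<L$ and put $m=\min(t-s,L-t)$. If $m\ge2$, choose $r$ with $2^{r+1}\le m<2^{r+2}$, and let $i$ be an integer nearest to $2^{-r}t$. The tent $g_{r,i}$ is supported in $[s,L]$ and has $g_{r,i}(t)\ge1/2$.

Condition on all variables except $\xi_{r,i}$. This fixes $z'$ and $z_0,\dots,z_s$. The coordinates of $z_t$ are then floors of independent uniform variables, on intervals of length between $2^{3r/4}/32$ and $L$. Hence

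$$
\mathbb P(t\text{ is an encounter}\mid z',z_0,\dots,z_s)\le C(1+m)^{-3d/4}.
$$

The bound is trivial for $m<2$. For $d\ge2$, its sum over $t$ is bounded uniformly in $s$ and $L$. Summing over ordered encounter times, starting with the last, gives $\mathbb E\binom{\mathcal N}{j}\le C^j$. Therefore, for small $\varepsilon\ge0$,

$$
\mathbb E(1+\varepsilon)^{\mathcal N}\le\frac1{1-C\varepsilon}.\tag{21}
$$

Turn a route $z$ into a continuous-time path $\gamma$ as follows. Allot $d$ slots of length $\tau$ to each step, one for each coordinate. If that coordinate changes, the jump occurs at an independent uniform time in its slot. Write $|z|$ for the number of jumps. Two paths can visit a common site within a slot only if the step starts at an encounter. There are thus at most $d\mathcal N$ such slots.

*Second moment.* By (16), $G=\int Q\,d\omega$, where

$$
Q(\omega)=\psi(\omega_0-1_x)\,\mathcal A(\omega)\,\psi(\omega_\beta-1_y).
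$$

Sample a history from the ground-state probability density, and add one $a$ atom that follows an independent path $\gamma$. The resulting history has the probability density

$$
P(\omega)=\psi(\omega_0-1_x)\,\psi(\omega_\beta-1_y)\;\mathbb E_z\sum_\gamma\tau^{-|z|}\mathcal A(\omega-\gamma).
$$

The sum runs over paths with route $z$ whose jumps are $a$-hops of $\omega$, and for which $\omega-\gamma$ has nonnegative occupations.

Since $P>0$ implies $Q>0$, the Cauchy-Schwarz inequality gives

$$
\frac1G\le\int\frac{P^2}Q\,d\omega=\mathbb E_{z,z'}I(z,z'),\tag{22}
$$

where

$$
I(z,z')=\int d\omega\sum_{\gamma,\gamma'}\tau^{-|z|-|z'|}\,\psi(\omega_0-1_x)\,\psi(\omega_\beta-1_y)\,\frac{\mathcal A(\omega-\gamma)\,\mathcal A(\omega-\gamma')}{\mathcal A(\omega)}.
$$

Fix $z,z'$ and put $\zeta=\omega-\gamma-\gamma'$. An occupation of $\zeta$ can equal $-1$, but only at a site where the two paths coincide. At slot boundaries the positions of both paths are fixed by the routes, so $\zeta$ determines $\omega$ there. The integral therefore factorizes over slots:

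$$
I=\langle\psi_y,\mathcal M_{dL}\cdots\mathcal M_1\psi_x\rangle,\qquad\psi_x(\zeta)=\psi(\zeta+1_x).\tag{23}
$$

Here $\psi_x,\psi_y$ are unit vectors on integer-valued configurations. The nonnegative matrix $\mathcal M_i$ collects the integral and the sums belonging to slot $i$.

*Estimate for one slot.* Let $\sigma$ be the current value of $\omega$, and let $u,v$ be the current positions of $\gamma,\gamma'$. The ratio of weights in $I$ has four kinds of factors.

1. The potential energy in the exponent is
$$W(\sigma-1_u)+W(\sigma-1_v)-W(\sigma)=W(\zeta)-U\,\mathbf 1_{u=v}.$$
The interspecies interaction produces no correction, because it is linear in the $a$ occupations.

2. A hop used by neither path contributes $t_e(\sigma-1_u)\,t_e(\sigma-1_v)/t_e(\sigma)$. The amplitude $t_e$ is a product of nondecreasing single-site factors. So this contribution equals $t_e(\zeta)$ if $u\ne v$, and is at most $t_e(\zeta+1_u)$ if $u=v$.

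3. A hop used by only one path, say $\gamma$, leaves $\zeta$ unchanged. It contributes $\tau^{-1}t_e(\sigma-1_v)/t_e(\sigma)\le\tau^{-1}$.

4. A hop used by both paths changes $\zeta$ by $-e$. It contributes $\tau^{-2}/t_e(\sigma)$.

The triple $(\omega,\gamma,\gamma')$ is determined by the history $\zeta$, with any hop of kind 4 marked, together with the times of the hops of kind 3. The upper bounds below do not depend on those times. Integrating over each such time therefore cancels its factor $\tau^{-1}$.

Let $B$ be the set of sites visited by both paths in the slot. It depends only on $z,z'$, and $|B|\le2$. If $B$ is empty, then $\mathcal M_i\le e^{-\tau K}$ entry by entry, so $\|\mathcal M_i\|\le1$.

Otherwise, use the variable $\tilde\sigma=\zeta+\sum_{u\in B}1_u$, whose occupations are nonnegative. Factors of kind 2 are at most $t_e(\tilde\sigma)$. The potential energy is at least

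$$
W(\tilde\sigma)-U\sum_{u\in B}X_u(\tilde\sigma)-U .
$$

A hop of kind 4 crosses the bond $B$, and just before it we have $\tilde\sigma=\sigma+e$. It is thus an allowed hop $-e$ of $\tilde\sigma$, with weight $\tau^{-2}/t_{-e}(\tilde\sigma)$.

Let $\Xi$ be the symmetric matrix with entries $\tau^{-2}/t_e$ on the allowed $a$-hops within $B$, and zero elsewhere. In the variable $\tilde\sigma$ we have shown that, entry by entry,

$$
\mathcal M_i\le\exp\Big[-\tau\Big(K-U\sum_{u\in B}X_u-U-\Xi\Big)\Big].\tag{24}
$$

Since $\tau^{-2}=UJR$, the row-sum bound and (10) give $\Xi\le CU\sum_BY_u$. Equations (13) and (15) then imply

$$
K-U\sum_{u\in B}X_u-U-\Xi\ge\Big(\frac12-\frac{CU}{\delta R}\Big)K-CU\ge-CU.
$$

The last step uses $U/(\delta R)=\eta^2J/\delta\le C_0^{-2}$. Entrywise domination of nonnegative matrices implies domination of their norms, so $\|\mathcal M_i\|\le e^{CU\tau}=e^{C\eta}$.

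It follows from (23) that $I\le e^{C\eta\mathcal N}$. Equations (21) and (22) now give (20).

*Long-range order.* Since $e^{-\beta K}$ is a contraction, (20) implies

$$
\|\Gamma_y\psi-e^{-\beta K}\Gamma_x\psi\|^2\le C\eta
$$

for every $y$, including $y=x$. The triangle inequality gives $\|\Gamma_x\psi-\Gamma_y\psi\|^2\le C\eta$.

Equation (13) gives $\langle(p_x-\rho)^2\rangle\le2\langle F_x\rangle\le CR$. As $a_x^\dagger=\Gamma_x\sqrt{p_x+1}$, we obtain

$$
\|a_x^\dagger\psi-\sqrt R\,\Gamma_x\psi\|^2\le\frac{\langle(p_x-\rho)^2\rangle}R\le C.
$$

Since $\eta R\ge1$, it follows for $x\ne y$ that

$$
2\Big(\frac{N_a}V+1-\langle a_x^\dagger a_y\rangle\Big)=\|a_x^\dagger\psi-a_y^\dagger\psi\|^2\le C\eta R.
$$

Also $N_a/V\ge\rho-C\sqrt R\ge R/2$, because $R\ge C_0$. This proves (7), the case $x=y$ being immediate.

Finally, let $E_+$ be the lowest energy in the sector $(N_a+1,N_b)$. Then $G\le e^{-\beta(E_+-E_0)}$, so (20) gives $E_+-E_0\le C\eta/\beta\le CU/L$. This completes the proof of Theorem 2. ∎

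## IV. Phase diagram and discussion

### 1. Effect of $U_{ab}$

At fixed $\mu_a$, Theorem 1 gives a plateau $N_b=nV$ whose width in $\mu_b$ is at least

$$
U-|U_{ab}|-2C_0J(n+1).
$$

This holds for repulsive and attractive coupling and for every $\rho\ge0$.

The leading term is the best possible bound that is uniform in $\rho$. To see this, take $J=0$, $n\ge1$ and half-integer $\rho$. The lowest value of (3) is $U/8$ for $k=0$, and $U/8+D/2\mp\nu$ for $k=\pm1$. The plateau then ends exactly at $|\nu|=D/2$.

### 2. Effect of the field $h$

Write $\mu=(\mu_a+\mu_b)/2$ and $h=(\mu_a-\mu_b)/2$. For integers $n_a\ge n_b\ge1$, choose

$$
\mu_a=U(n_a-\tfrac12)+U_{ab}n_b,\qquad\mu_b=U(n_b-\tfrac12)+U_{ab}n_a .
$$

Then $h=l(U-U_{ab})/2$ with $l=n_a-n_b$, as in Ref. [6], and $\mu$ lies at the centre of the base of the corresponding lobe. With $n=n_b$ we have $\rho=n_a$ and $\nu=0$. Both theorems also apply with the components exchanged. For $d\ge2$ they give the following phases.

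| Tunnelling | Component $a$ | Component $b$ |
|---|---|---|
| $J<\dfrac{D}{2C_0(n_a+1)}$ | Mott insulator | Mott insulator |
| $\dfrac{C_0U}{n_a+1}\le J<\dfrac{D}{2C_0(n_b+1)}$ | condensate | Mott insulator |
| $\dfrac{C_0U}{n_b+1}\le J\le\dfrac{D(n_b+1)}{2C_0(n_a+1)}$ | condensate | condensate |

The second interval is nonempty when $n_a+1>2C_0^2(U/D)(n_b+1)$. The onset of condensation in $a$ is then located up to a factor independent of the fillings.

If also $(n_b+1)^2\ge2C_0^2(U/D)(n_a+1)$, all three phases occur, and the onset in $b$ is located to the same accuracy. The exact model then has at least two separate transitions. At these chemical potentials, the formulas of Ref. [6] give $2dJ=U/(4n_a+2)$ and $2dJ=U/(4n_b+2)$. The table confirms their scaling with the fillings.

For $U_{ab}\ge0$, shifting $\mu$ by $s$ at fixed $h$ gives $\rho=n_a+s/U$ and $\nu=Ds/U$. Theorem 1 therefore covers the triangle

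$$
|s|\le\frac U2-C_0\frac UD\,J(n_b+1).
$$

Its base is the entire base of the mean-field $b$ lobe of Ref. [6].

### 3. Fixed magnetization

Let $\psi$ be a ground state in the region (8), with total atom number $N$ and magnetization $M$. A state with the same magnetization and total number $N'$ has $N'-N=2(N_b'-nV)$. Equation (4) gives, for the lowest energies of (1) in these sectors,

$$
E(N',M)-E(N,M)\ge\frac\Delta2\,|N'-N|.
$$

Thus $\psi$ remains the unique ground state at magnetization $M$ when $\mu$ changes by less than $\Delta/2$. At fixed $M$ the system is incompressible, although it contains a condensate. The reason is that the constraint allows an $a$ atom to be added only together with a gapped $b$ atom.

## V. Conclusions and summary

We have proved that the hybrid phase found in mean-field theory is a phase of the full two-component Bose-Hubbard model in every dimension $d\ge2$. In the region (8), the majority component is condensed and has a vanishing addition energy. The minority component has a volume-independent charge gap, and its one-body correlations decay exponentially, as do the counterflow and pair correlations.

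The constants have not been optimized, and the proof of condensation requires a large majority filling. The results do not determine the precise boundaries or the order of the transitions. They concern the magnetization sectors selected by some chemical potentials. These come within a bounded distance of every large value of $M/V$, but we do not exclude jumps between them.
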